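# The strong phase transition for randomly projected polytopes and ℓ₁ recovery

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the neighborliness of a randomly projected simplex or cross-polytope has a sharp threshold in proportional dimensions, and we give an exact formula for it. Equivalently, we determine how many random measurements ℓ₁ minimization needs to recover *every* sparse vector. The threshold is the same for all matrices with independent standardized subgaussian entries. At every aspect ratio it lies strictly above the Donoho–Tanner strong curve and Stojnic's improvement of it. The main tool is a strengthening of Gordon's escape theorem that holds for all sets and is exact for all families closed under products, convex or not.

## 1. Introduction

Let $A$ be an $n\times N$ matrix.

- Let $k^\pm(A)$ be the largest $k$ such that every $k$-sparse $x_0$ is the unique minimizer of $\|x\|_1$ subject to $Ax=Ax_0$.
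- Let $k^+(A)$ be the largest $k$ such that every $k$-sparse probability vector is the only probability vector with its image under $A$.

These numbers are the neighborliness of the images of the cross-polytope and the simplex: any $k$ vertices, with no antipodal pair in the first case, span a face [D, DT05, DT]. We write $\star$ for either superscript. We use the standard null space descriptions:

- $k^\pm(A)<k$ if and only if some nonzero $x\in\ker A$ has $\|x_I\|_1\ge\|x_{I^c}\|_1$ for a set $I$ with $|I|\le k$.
- $k^+(A)<k$ if and only if some nonzero $x\in\ker A$ has $\sum x_i=0$ and at most $k$ positive entries.

In particular $k^\pm\le k^+$.

### 1.1 Previous results

Suppose $n/N\to\delta$. The *weak* threshold, for a typical face, is known exactly [VS, D, DT05] and is universal [BLM, OT]. That problem concerns a single convex cone. The *strong* problem, for all faces at once, concerns a union of exponentially many cones.

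For Gaussian matrices, Donoho and Tanner [D, DT05, DT] located the curve $k/n=\rho_S^\star(\delta)$ at which the *expected* number of lost faces starts to diverge. They showed in [DT] that $\rho_S^\star(\delta)\sim 1/(2e\log(1/\delta))$ as $\delta\to0$. A first moment bounds $k^\star$ only from below. The best lower bounds I know are Stojnic's [S1], from an exponential form of Gordon's inequality [G]. Amelunxen, Lotz, McCoy and Tropp [ALMT, §10] write that "it remains an open question to prove that a strong phase transition exists and to identify its exact location". We answer this question.

Free energies of Ising and spherical perceptrons, and of orthogonally invariant Ising models, were determined recently; see [O1, O2, CM] and the references in [CM]. In particular, [O2] gives the limit of $N^{-1}\min|Ax|$ over $x\in\{\pm1\}^N$ for Gaussian $A$. Theorem 2 below treats general sets and general entries.

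### 1.2 New results

Throughout, $A$ has independent entries with mean 0, variance 1 and uniformly bounded subgaussian norms. We write $G$ for the Gaussian case. We assume $n/N\to\delta\in(0,\infty)$, except in Theorem 4. The Euclidean norm is $|\cdot|$, and $Z$ is a standard Gaussian vector or scalar.

A *profile* of length $\tau$ is a nondecreasing step function $\gamma:[0,\tau)\to[0,\infty)$. Say $\gamma=m_j$ on $[t_{j-1},t_j)$, where $0=t_0<\dots<t_r=\tau$. Given a function $f$ on a Euclidean space, set
$$f_r=f,\qquad f_{j-1}(z)=\frac1{m_j}\log \mathbb E\exp\Big(m_jf_j\big(z+\sqrt{t_j-t_{j-1}}\,Z\big)\Big),\qquad \mathcal C_\gamma f=f_0(0).$$
When $m_j=0$, the step is an ordinary expectation. With $\|\gamma\|=\int_0^\tau\gamma$, put
$$S_\gamma(\delta)=\min_{b>\|\gamma\|}\frac12\Big[b+\delta\int_0^\tau\frac{dt}{\ell_b(t)}\Big],\qquad \ell_b(t)=b-\int_t^\tau\gamma .$$
The minimizer is characterized by $\delta\int_0^\tau\ell_b^{-2}=1$. Let $\Gamma$ be the set of profiles of length 1.

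For $a>0$ and $\lambda\ge0$, define two functions of a real variable:
$$f^\pm_{a,\mu,\lambda}(z)=\max\Big\{\frac{(|z|+\mu)^2}{2a}-\lambda,\ \frac{(|z|-\mu)_+^2}{2a}\Big\}\qquad(\mu\ge0),$$
$$f^+_{a,\mu,\lambda}(z)=\max\Big\{\frac{(z+\mu)^2}{2a}-\lambda,\ \frac{(z+\mu)_-^2}{2a}\Big\}\qquad(\mu\in\mathbb R).$$

**Theorem 1 (the strong threshold).** *For $0<\delta<1$ and $\star\in\{+,\pm\}$, almost surely*
$$\frac{k^\star(A)}N\longrightarrow\kappa^\star(\delta):=\sup_{\gamma\in\Gamma,\ a>0,\ \mu,\ \lambda>0}\ \frac{S_\gamma(\delta)-a/2-\mathcal C_\gamma f^\star_{a,\mu,\lambda}}{\lambda}.\tag{1}$$

This comes from a general theorem. Let $\mathbb S_N=\{x\in\mathbb R^N:|x|^2=N\}$. For a nonempty bounded $T\subset\mathbb R^N$, put
$$\sigma(A,T)=\frac1N\inf_{x\in T}|Ax|,\qquad h_T(z)=\sup_{x\in T}x\cdot z,\qquad W_\gamma(T)=\frac1N\,\mathcal C_\gamma h_T .$$
A family $\mathbf T=(T_N)_{N\ge N_0}$ of nonempty compact sets $T_N\subset\mathbb S_N$ is *product-closed* if $T_N\times T_M\subset T_{N+M}$. Then $NW_\gamma(T_N)$ is superadditive, so $W_\gamma(\mathbf T)=\lim W_\gamma(T_N)$ exists.

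**Theorem 2 (exact escape theorem).**

*(a) For any nonempty compact sets $T_N\subset\mathbb S_N$ and any $\gamma\in\Gamma$, almost surely*
$$\sigma(A,T_N)\ge S_\gamma(\delta)-W_\gamma(T_N)-o(1).$$

*(b) If $\mathbf T$ is product-closed, then almost surely*
$$\sigma(A,T_N)\longrightarrow\Delta:=\sup_{\gamma\in\Gamma}\big[S_\gamma(\delta)-W_\gamma(\mathbf T)\big]_+ .$$

For $\gamma=0$, part (a) is the asymptotic form of Gordon's bound, since $S_0(\delta)=\sqrt\delta$ and $W_0$ is the normalized Gaussian width. Constant profiles give Stojnic's bound. So the thresholds of [S1] are at most $\kappa_1^\star(\delta)$, which we define as the supremum in (1) over constant profiles.

**Theorem 3 (the earlier bounds are never sharp).** *For all $0<\delta<1$,*
$$\delta\rho_S^\star(\delta)<\kappa_1^\star(\delta)<\kappa^\star(\delta).$$

The constant $2e$ of [DT] is nevertheless the true one.

**Theorem 4.** *If $N/n\to\infty$ and $\log N=o(n)$, then in probability*
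$$k^\star(G)=(1+o(1))\frac{n}{2e\log(N/n)}.$$
*Consequently $\kappa^\star(\delta)\sim\delta/(2e\log(1/\delta))$ as $\delta\to0$.*

We also obtain the exact lower restricted isometry constant (Corollary 13). Like the Parisi formula, (1) is an optimization over one monotone function. I do not have a closed form for it.

### 1.3 Sources of the method

The lower bound uses a Poisson interpolation as in [FL], with a monotone coupling of overlaps in the spirit of [M1]. The upper bound is the cavity scheme of [ASS] with blocks of coordinates, as in [P2, O2]. The quadratic change of measure on a cascade also appears in [O2].

Lemma 5 is a form of the martingale representation in [M2]. Lemma 8 is related to the equivalence of the Parisi and Crisanti–Sommers formulas [T]. The treatment of large coordinates follows [OT], and the perturbation in Section 8 follows an idea of [ACZ]. Multi-level formulas for min–max problems were put forward in [S2].

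## 2. Properties of $W_\gamma$

Let $B$ be a Brownian motion in $\mathbb R^D$ with filtration $(\mathcal F_t)$. For square-integrable $\mathcal F_\tau$-measurable $X$, put $X_t=\mathbb E[X\mid\mathcal F_t]$ and
$$J_\gamma(X)=\mathbb E\,X\cdot B_\tau+\frac12\int_0^\tau\gamma(t)\,\mathbb E|X_t|^2\,dt .$$

**Lemma 5.** *Let $\Omega\subset\mathbb R^D\times\{0,1\}$ be closed and nonempty. Let $c$ be continuous with at most quadratic growth, and let $f(z)=\sup_{(x,\xi)\in\Omega}[x\cdot z-c(x,\xi)]$. Then*
$$\mathcal C_\gamma f=\sup\{J_\gamma(X)-\mathbb Ec(X,\xi)\},$$
*where the supremum is over square-integrable $\mathcal F_\tau$-measurable pairs $(X,\xi)\in\Omega$.*

*Proof.* If $\Omega$ is compact, then $f$ is Lipschitz. The Boué–Dupuis formula, applied step by step [BD, AC], gives
$$\mathcal C_\gamma f=\sup_{u\text{ adapted}}\mathbb E\Big[f\Big(B_\tau+\int\gamma u\,dt\Big)-\frac12\int\gamma|u|^2dt\Big].$$
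Write $f$ as a supremum and select the maximizer measurably. For fixed $(X,\xi)$, the terms involving $u$ are $\mathbb E\int\gamma\,(X_t\cdot u_t-|u_t|^2/2)\,dt$. They are maximized by $u_t=X_t$. For general $\Omega$, exhaust by compact sets, using monotone convergence on the left and truncation on the right. ∎

For $c>0$, let $\gamma^{(c)}(t)=c^{-1}\gamma(t/c^2)$, a profile of length $c^2\tau$. The definitions give
$$W_{\gamma^{(c)}}=cW_\gamma,\qquad S_{\gamma^{(c)}}=cS_\gamma,\qquad\|\gamma^{(c)}\|=c\|\gamma\|.\tag{2}$$
Let $\mathcal K_C$ be the set of profiles with $\tau\le C$ and $\|\gamma\|\le C$.

**Lemma 6.** *Let $T_j\subset\mathbb S_{N_j}$ be nonempty and compact. If $W_\gamma(T_j)$ converges for every $\gamma\in\mathcal K_C$, then it converges uniformly on $\mathcal K_C$.*

*Proof.* Put $\overline W_\gamma=W_\gamma-\|\gamma\|/2$. By Lemma 5, profiles of equal length satisfy
$$|\overline W_\gamma(T)-\overline W_{\gamma'}(T)|\le\tfrac12\textstyle\int|\gamma-\gamma'|.$$
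Now run the recursion for $h_T$ over a final interval $E$ of length $s$. By Lemma 5 with $c(x)=-x\cdot z$, the result exceeds $h_T(z)+\frac N2\int_E\gamma$ by an amount in $[0,N\sqrt s]$. So deleting $E$ changes $\overline W_\gamma(T)$ by at most $\sqrt s$.

Delete an interval of length between $\varepsilon$ and $2\varepsilon$ so that the remaining length is a multiple of $\varepsilon$. (Delete everything if $\tau<\varepsilon$.) The remaining profile is monotone and bounded by $C/\varepsilon$, and such functions form a totally bounded subset of $L^1$. Hence $\mathcal K_C$ splits into finitely many classes on each of which $\overline W_\gamma(T)$ varies by $O(\sqrt\varepsilon)$, for all $N$ and $T$ at once. ∎

## 3. Spin glass tools

Fix $\beta>0$. Put
$$g_i(x)=(Ax)_i/\sqrt N,\qquad w_i=e^{-\beta g_i^2/2}.$$
Brackets $\langle\cdot\rangle$ denote averages over independent samples $x^1,x^2,\dots$ from a random Gibbs measure. The *overlaps* are $R_{ll'}=x^l\cdot x^{l'}/N$.

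Suppose the Gibbs weight depends on row $i$ only through the factor $w_i$. Let $\langle\cdot\rangle_{-i}$ be the measure without that factor. Jensen's inequality and Chebyshev's association inequality give, for $r>0$,
$$-\tfrac\beta2\langle g_i^2\rangle_{-i}\le\log\langle w_i\rangle_{-i}\le0,\qquad\langle|g_i|^r\rangle\le\langle|g_i|^r\rangle_{-i}.\tag{3}$$
So one row changes a log partition function by $O(1)$ in $L^2$, and all moments of $g_i$ under $\mathbb E\langle\cdot\rangle$ are bounded.

Until Section 6 we take $A=G$. We use three standard tools.

**(A) Ruelle cascades** ([P, §2.3 and Theorem 4.4]; see also [O2, §2]). Call a probability measure $\zeta$ on $[0,\tau]$ *finite* if its support is a finite set $q_0<\dots<q_r=\tau$. We identify $\zeta$ with its distribution function on $[0,\tau)$. These functions are exactly the profiles with values below 1.

The cascade of $\zeta$ is a family of random probability weights $v_\alpha$ on the leaves $\alpha\in\mathbb N^r$ of a tree. Let $z(\alpha)$ be an independent Gaussian field, obtained by summing independent increments from the root to $\alpha$. Its coordinates are independent, each with covariance $q_{\alpha\wedge\alpha'}$. Here $\alpha\wedge\alpha'$ is the depth of the last common ancestor. For $f$ Lipschitz or concave quadratic, the following hold.

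1. We have $\mathbb E\log\sum_\alpha v_\alpha e^{f(z(\alpha))}=\mathcal C_\zeta f$. Given the root increment, the variance of this logarithm is bounded in terms of $\zeta$ alone.
2. Reweight by $e^{f(z(\alpha))}$ and normalize. After relabeling the tree, the weights have their original law. The field is independent of them, and is generated down the tree by the Gaussian kernels tilted by $e^{m_j(f_j-f_{j-1})}$. In particular $q_{\alpha^1\wedge\alpha^2}$ has law $\zeta$, both before and after reweighting.

By 2, independent fields on the same tree contribute additively in 1.

**(B) Ghirlanda–Guerra perturbation** ([P, Theorems 2.13–2.17 and 3.2]; the proofs use only that $R_{ll}=1$). Let $H$ be a random function on a finite set $T\subset\mathbb S_N$. Add to it
$$\psi_u=N^{1/3}\sum_{p\ge1}2^{-p}u_p\,\psi^{(p)},$$
where the $\psi^{(p)}$ are independent centered Gaussian fields with covariances $(x\cdot x'/N)^p$. This changes the expected log partition function by $O(N^{2/3})$.

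Assume that the log partition function has variance at most $CN$ for all $u\in[0,3]^{\mathbb N}$. Let $\mathfrak d(u)\ge0$ be a summable weighted total of the errors in the Ghirlanda–Guerra identities. Then the mean of $\mathfrak d$ over uniform $u\in[1,2]^{\mathbb N}$ is at most some $\varepsilon_N\to0$ depending only on $C$.

Suppose $\mathfrak d\to0$ along a sequence on which the overlap array converges in law. Then the limit law $\zeta$ of $R_{12}$ is supported in $[0,1]$. Moreover, the limit array is the limit of the cascade arrays $(q_{\alpha^l\wedge\alpha^{l'}})$ of any finite measures $\zeta_j\to\zeta$ on $[0,1]$.

If $\Theta_N(u)$ is uniformly bounded, we can select $u_N$ with
$$\mathfrak d(u_N)\to0,\qquad\Theta_N(u_N)\ge\mathbb E_u\Theta_N-o(1).$$
Indeed, take a point where $\Theta_N-\mathfrak d/\sqrt{\varepsilon_N}$ is at least its mean. The same works with an additional averaged parameter.

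**(C) Continuity.** Let $\xi_k(x,x')$ be random $\mathbb R^s$-valued kernels with $\mathbb E\langle|\xi_k(x^1,x^2)|^2\rangle$ bounded. Suppose the array $(\xi_k(x^l,x^{l'}))_{l\ne l'}$ converges in law. Then $\langle\xi_k\rangle$ converges in law, and the limit depends only on the limit array. To see this, truncate, and write the joint moments of $\langle\xi_k\rangle$ using further replicas.

Suppose one coordinate is a function $\Xi(x)>0$ with $\mathbb E\langle\log^2\Xi\rangle$ bounded. Then $\log\langle\Xi\rangle$ is bounded in $L^2$, since it lies between $\langle\log\Xi\rangle$ and $\langle\Xi\rangle$. So $\mathbb E\log\langle\Xi\rangle$ converges. Likewise $\mathbb E[\langle\xi\rangle/\langle\Xi\rangle^2]$ converges for each coordinate $\xi$ for which this ratio is bounded in $L^2$. Both limits depend only on the limit array.

### Two computations

For a probability measure $\zeta$ on $[0,1]$, define
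$$L(t)=\frac1\beta+\int_t^1\zeta([0,s])\,ds,\qquad\Phi(\zeta)=-\frac12\int_0^1\frac{dt}{L(t)},\qquad p_\zeta(t)=\delta\int_0^t\frac{ds}{L(s)^2}.$$
Set $p_\zeta(t)=0$ for $t<0$. Both $\Phi(\zeta)$ and $p_\zeta$, the latter in the uniform norm, are weakly continuous in $\zeta$.

**Lemma 7.** *Let $\zeta$ be finite and let $f(z)=-\beta z^2/2$.*

*(i) We have $\mathcal C_\zeta f=\Phi(\zeta)$. After reweighting by $e^f$, the field $\sqrt\delta\,\beta z(\alpha)$ is centered Gaussian with covariance $p_\zeta(q_{\alpha\wedge\alpha'})$.*

*(ii) Let $\eta$ be the image of $\zeta$ under $p_\zeta$. It has length $p_\zeta(1)\le\delta\beta^2$, and*
$$\|\eta\|\le\delta\beta,\qquad S_\eta(\delta)=\delta\beta/2-\delta\Phi(\zeta).$$

*Proof.* (i) Gaussian integration gives
$$f_j(z)=-\frac{z^2}{2L(t_j)}-\frac12\int_{t_j}^1\frac{dt}{L(t)}.$$
Let $\theta_j=L(t_j)/L(t_{j-1})$. The tilted kernel from $z_{j-1}$ to $z_j$ is Gaussian with mean $\theta_jz_{j-1}$ and variance $\theta_j(t_j-t_{j-1})$. Hence $z_j/L(t_j)$ has independent centered increments, of variances $\int_{t_{j-1}}^{t_j}L^{-2}$. Finally, $1/L(1)=\beta$.

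(ii) For the profile $\eta$ and $b=\delta\beta$, we have $\ell_b(p_\zeta(t))=\delta/L(t)>0$. Changing variables gives $\delta\int\ell_b^{-2}=1$ and $\int\ell_b^{-1}=-2\Phi(\zeta)$. So $b$ is the minimizer and the value is as stated. ∎

**Lemma 8.** *Let $\zeta$ be any probability measure on $[0,1]$, and let $\eta$ be finite on $[0,\tau]$. Let $q$ and $\pi$ be their quantile functions. Then*
$$\delta\Phi(\zeta)-\frac\tau2+\frac12\int_0^1q\pi\le\frac\tau{2\beta}-S_\eta(\delta).$$

*Proof.* By continuity, assume that $\zeta$ is finite. Choose $0=u_0<\dots<u_r=1$ so that $(q,\pi)$ equals a constant $(q_j,\pi_j)$ on $(u_j,u_{j+1})$. Put $(q_{-1},\pi_{-1})=(0,0)$ and $(q_r,\pi_r)=(1,\tau)$. Join these points in order by a polygonal path in the $(t,s)$ plane.

Let $\ell(s)=\delta/L(0)+\int_0^s\eta$. On segment $j$, which ends at $(q_j,\pi_j)$, we have $dL=-u_j\,dt$ and $d\ell=u_j\,ds$. Define
$$\chi=\ell L-\delta-\delta\log\frac{\ell L}\delta\ \ge0,\qquad\omega=\Big(L-\frac\delta\ell\Big)ds-\Big(\ell-\frac\delta L\Big)dt.$$
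Then $d\chi=u_j\omega$ on segment $j$. On segment 0 we have $\ell L=\delta$, so $\chi$ and $\omega$ vanish there. Write $\chi_j$ for the value of $\chi$ at the end of segment $j$. Since $1/u_j$ decreases, summation by parts gives
$$\int\omega=\sum_{j=1}^r\frac{\chi_j-\chi_{j-1}}{u_j}\ge0.$$

On the other hand, $L\,ds-\ell\,dt=d(Ls-\ell t)+u_j\,d(st)$, and
$$\sum_ju_j(q_j\pi_j-q_{j-1}\pi_{j-1})=\tau-\int_0^1 q\pi.$$
Therefore
$$0\le\int\omega=\frac\tau\beta+\tau-\int_0^1 q\pi-2\delta\Phi(\zeta)-\Big[\ell(\tau)+\delta\int_0^\tau\frac{ds}\ell\Big].$$
The bracket is at least $2S_\eta(\delta)$. ∎

## 4. The Gaussian lower bound

**Proposition 9.** *For nonempty compact $T_N\subset\mathbb S_N$ and $\gamma\in\Gamma$,*
$$\mathbb E\,\sigma(G,T_N)^2\ge[S_\gamma(\delta)-W_\gamma(T_N)]_+^2-o(1).$$

*Proof.* First let $T\subset\mathbb S_N$ be a finite set. Fix $\beta$ and a finite measure $\eta$ on $[0,\tau]$ with atoms $\pi_j$. Take its cascade $(v_\alpha)$ and field $z(\alpha)\in\mathbb R^N$. Let $n_t$ be an independent Poisson variable with mean $tn$. Using an infinite supply of Gaussian rows, set
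$$F_u(t)=\frac1N\mathbb E\log\sum_\alpha\sum_{x\in T}v_\alpha\,e^{\sqrt{1-t}\,z(\alpha)\cdot x+\psi_u(x)}\prod_{i\le n_t}w_i(x).$$
By (A), (3) and $\mathbb E|n_1-n|\le\sqrt n$, uniformly in $u$,
$$F_u(0)\le W_\eta(T)+\frac{\log|T|}N+o(1),\qquad F_u(1)\ge-\frac\beta2\mathbb E\sigma(G,T)^2-o(1).$$
Differentiating the Poisson law and using Gaussian integration by parts gives
$$F_u'(t)=\frac nN\,\mathbb E\log\langle w\rangle-\frac\tau2+\frac12\mathbb E\langle\pi_{\alpha^1\wedge\alpha^2}R_{12}\rangle,\tag{4}$$
where $w$ is the factor of a fresh row. This derivative is uniformly bounded.

Summing out $\alpha$ leaves a random Hamiltonian on $T$. We check the variance hypothesis of (B). Condition on $n_t$, the rows, $\psi_u$ and the root increment. By (A), the conditional variance is $O(1)$. The conditional mean has variance $O(N)$ by the Efron–Stein inequality: use (3) for the rows and for $n_t$, and the Gaussian Poincaré inequality for the other variables.

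By (B), select $(t_N,u_N)$ at which $\mathfrak d\to0$ and (4) is at least its average over $(t,u)$, up to $o(1)$. Consider any subsequence on which the overlap array converges, and let $\zeta$ be the limit law of $R_{12}$.

By (B), (C) and Lemma 7(i), the first term of (4) tends to $\delta\Phi(\zeta)$. By (A), the variable $\pi_{\alpha^1\wedge\alpha^2}$ has law $\eta$. Among couplings with given marginals, the monotone one maximizes the expected product. So the last term has upper limit at most $\frac12\int q\pi$. By Lemma 8, the average of (4) is at most $\tau/(2\beta)-S_\eta(\delta)+o(1)$. Thus
$$-\frac\beta2\mathbb E\sigma(G,T)^2\le W_\eta(T)-S_\eta(\delta)+\frac\tau{2\beta}+\frac{\log|T|}N+o(1).\tag{5}$$

To prove the proposition, we may pass to a subsequence on which $S_\gamma(\delta)-W_\gamma(T_N)\to D>0$. Let $T\subset T_N$ be an $\varepsilon\sqrt N$-net with at most $(3/\varepsilon)^N$ points. For large $\beta$, the profile $\eta=\gamma^{(\beta D)}$ takes values below 1. By (2) and (5),
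$$\mathbb E\sigma(G,T)^2\ge D^2-\frac2\beta\log\frac3\varepsilon-o(1).$$
Since $\mathbb E\|G\|^2=O(N)$, replacing $T$ by $T_N$ costs $O(\varepsilon)$. Let $\beta\to\infty$ and then $\varepsilon\to0$. ∎

## 5. The Gaussian upper bound

**Proposition 10.** *Let $\Sigma\subset\mathbb S_M$ be a finite nonempty set, let $d\ge1$ be an integer, and let $\delta=d/M$. For $G$ of size $kd\times kM$,*
$$\limsup_{k\to\infty}\mathbb E\sigma(G,\Sigma^k)^2\le\sup_{\gamma\in\mathcal K_\delta}\big[2S_\gamma(\delta)-2W_\gamma(\Sigma)-\tau(\gamma)\big],$$
*where $\tau(\gamma)$ is the length of $\gamma$.*

*Proof.* Put $N=kM$, $n=kd$ and
$$\mathcal Z_k=\sum_{x\in\Sigma^k}e^{\psi_u(x)}\prod_{i\le n}w_i(x).$$
Let $\langle\cdot\rangle$ be the associated Gibbs average. The variance hypothesis of (B) holds as in Section 4.

*Step 1: adding a block.* Let $\epsilon=1/(k+1)$. At a point $(x,y)\in\Sigma^k\times\Sigma$, the rows of the next system are
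$$\hat g_i(x,y)=\sqrt{1-\epsilon}\,g_i(x)+\sqrt{\epsilon/M}\;b_i\cdot y\qquad(i\le n+d),$$
with independent standard Gaussian vectors $b_i\in\mathbb R^M$.

The covariances of the perturbations of the two systems differ uniformly by $O(N^{-1/3})$. By Gaussian interpolation, using $\psi_u(x)$ in both systems costs $o(1)$. Define
$$z(x)=-\frac\beta{\sqrt N}\sum_{i\le n}g_i(x)b_i,\qquad Q(x,x')=\frac{\beta^2}N\sum_{i\le n}g_i(x)g_i(x').$$
Given the old system, $z$ has independent Gaussian coordinates with covariance $Q$. Expanding the squares gives
$$\mathbb E\log\mathcal Z_{k+1}-\mathbb E\log\mathcal Z_k=\mathbb E\log\langle\Xi\rangle+o(1),$$
where
$$\Xi(x)=\sum_{y\in\Sigma}\exp\Big\{(1-\epsilon)\Big[z(x)\cdot y+\frac{M}{2\beta}Q(x,x)\Big]-\frac{\beta\epsilon}{2M}\sum_{i\le n}(b_i\cdot y)^2-\frac\beta2\sum_{i=n+1}^{n+d}\hat g_i(x,y)^2\Big\}.$$

The product $\prod_{i\le n} w_i(x)$ is a decreasing function of $Q(x,x)$. By the association inequality, for each fixed $C>0$ and large $N$,
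$$\mathbb E\langle e^{CQ(x,x)}\rangle\le(1-2C\beta^2/N)^{-n/2}=O(1).$$
Hence $\mathbb E\langle\Xi^2+\log^2\Xi\rangle$ is bounded uniformly in $u$ and large $k$.

By (B), select $u_k$ at which $\mathfrak d\to0$ and $\mathbb E\log\langle\Xi\rangle$ is at most its average over $u$, up to $o(1)$. Consider any subsequence on which the overlap array converges. Let $\zeta$ be the limit law of $R_{12}$, and choose finite $\zeta_j\to\zeta$.

*Step 2: identifying $Q$.* We claim that for $l=1,2$,
$$Q(x^1,x^l)-p_\zeta(R_{1l})\to0\quad\text{in probability under }\mathbb E\langle\cdot\rangle.\tag{6}$$
Let $\langle\cdot\rangle_+$ be the Gibbs measure reweighted by two more rows, that is, by $w=w_{n+1}w_{n+2}$. Put
$$D_i=\delta\beta^2g_i(x^1)g_i(x^l)-p_\zeta(R_{1l}),\qquad\overline D=\frac1{n+2}\sum_{i\le n+2}D_i.$$
The $n+2$ rows are exchangeable, so by (3),
$$\mathbb E\langle\overline D^2\rangle_+=\mathbb E\frac{\langle D_{n+1}D_{n+2}\,w(x^1)w(x^2)\rangle}{\langle w\rangle^2}+O(1/n).$$
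The ratio is bounded in $L^2$, again by (3). The two new rows are independent Gaussian fields whose covariance is the overlap. By (B) and (C), the expectation has the same limit as its analogue on the cascade of $\zeta_j$, with $p_{\zeta_j}$ in place of $p_\zeta$.

That analogue is zero. After reweighting, the two fields are independent given the sampled leaves, by (A). Each $D_i$ then has conditional mean zero, by Lemma 7(i).

Since $w\le1$, we obtain
$$\mathbb E\langle\overline D^2w(x^1)w(x^2)\rangle\le\mathbb E\langle\overline D^2\rangle_+\to0.$$
Under $\mathbb E\langle\cdot\rangle$, each $w(x^l)$ has a fixed law on $(0,1]$. So $\overline D\to0$ in probability, and (6) follows.

*Step 3: evaluating the increment.* By the law of large numbers, $\frac\epsilon M\sum_{i\le n}(b_i\cdot y)^2\to d$. Together with (6), this shows that $(\Xi(x^l))_l$ has the same limit law as samples, from the cascade of $\zeta_j$, of
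$$\exp\Big(\frac{M\tau_j}{2\beta}-\frac{\beta d}2\Big)\ \sum_{y\in\Sigma}e^{z(\alpha)\cdot y}\ \prod_{i=1}^de^{-\beta g_i(\alpha)^2/2}.$$
Here $\tau_j=p_{\zeta_j}(1)$. The fields $z$ and $g_i$ are independent, with covariances $p_{\zeta_j}(q_{\alpha\wedge\alpha'})$ and $q_{\alpha\wedge\alpha'}$ respectively.

Let $\eta_j$ be the image of $\zeta_j$ under $p_{\zeta_j}$. By (A) and Lemma 7, the expected logarithm of the cascade average is at least
$$M\Big[\frac{\tau_j}{2\beta}-\frac{\delta\beta}2+W_{\eta_j}(\Sigma)+\delta\Phi(\zeta_j)\Big]=M\Big[\frac{\tau_j}{2\beta}+W_{\eta_j}(\Sigma)-S_{\eta_j}(\delta)\Big].$$
Lemma 7(ii) gives $\eta_j^{(1/\beta)}\in\mathcal K_\delta$. By (2), the last expression is at least $-M\beta\mathcal E/2$, where $\mathcal E$ is the supremum in the proposition.

By (C) and the choice of $u_k$, the $u$-averaged increments have lower limit at least $-M\beta\mathcal E/2$. Summing them gives
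$$-\frac{\beta\mathcal E}2-o(1)\le\frac1N\mathbb E_u\mathbb E\log\mathcal Z_k\le\frac{\log|\Sigma|}M-\frac\beta2\mathbb E\sigma(G,\Sigma^k)^2+o(1).$$
Let $k\to\infty$ and then $\beta\to\infty$. ∎

## 6. Universality and the proof of Theorem 2

**Proposition 11.** *For each $\varepsilon>0$ there is $c>0$ such that, for large $N$ and every nonempty $T\subset\mathbb S_N$,*
$$\mathbb P\big(|\sigma(A,T)^2-\mathbb E\sigma(G,T)^2|>\varepsilon\big)\le e^{-cN}.$$

*Proof.* We use the standard bounds $\mathbb P(\|A\|>C\sqrt N)\le e^{-N}$ and $\mathbb E\|A\|^4=O(N^2)$. In Steps 1 and 2, $T$ is any nonempty subset of the ball of radius $2\sqrt N$. Take an $\varepsilon\sqrt N$-net $T'\subset T$ with at most $(5/\varepsilon)^N$ points. Put
$$\beta=\frac2\varepsilon\log\frac5\varepsilon,\qquad F(A)=\log\sum_{x\in T'}\prod_iw_i(x).$$
Then
$$\Big|\sigma(A,T)^2+\frac{2F(A)}{\beta N}\Big|\le\varepsilon+\frac{4\varepsilon\|A\|^2}N.\tag{7}$$

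*Step 1: concentration.* Reveal the rows one at a time. The $i$th martingale difference of $F$ equals that of $\log\langle w_i\rangle_{-i}$. By (3) and Jensen's inequality, this variable has a uniformly bounded exponential moment given the other rows. Bernstein's inequality for martingales and (7) give
$$\mathbb P\big(|\sigma(A,T)^2-\mathbb E\sigma(A,T)^2|>C\varepsilon\big)\le e^{-cN},\tag{8}$$
with $c=c(\varepsilon)$ independent of $T$.

*Step 2: bounded coordinates.* Suppose $|x_j|\le K$ for all $x\in T$ and all $j\notin I$. For $j\notin I$, differentiation in the entry $a_{ij}$ and (3) give
$$|\partial_{ij}^3F|\le C_{\beta,K}N^{-3/2}\langle1+|g_i|^3\rangle\le C_{\beta,K}N^{-3/2}\langle1+|g_i|^3\rangle_{-i}.$$
The last measure does not depend on row $i$. By Taylor's formula, replacing $a_{ij}$ by a Gaussian changes $\mathbb EF$ by $O(N^{-3/2})$. So replacing all columns outside $I$ changes $\mathbb EF$ by $O(\sqrt N)$. By (7), it changes $\mathbb E\sigma^2$ by at most $C\varepsilon+o(1)$.

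*Step 3: general sets.* For $x\in T\subset\mathbb S_N$, the set $I=\{j:|x_j|>K\}$ has at most $N/K^2$ elements. Replace $x_I$ by the nearest point $y$ of a fixed $\varepsilon\sqrt N$-net of the ball of radius $\sqrt N$ in $\mathbb R^I$. The modified set is a union of pieces $T_{I,y}$. For $K$ large, there are at most $e^{cN/2}$ pieces, with $c$ as in (8).

On each piece, Step 2 lets us make the columns outside $I$ Gaussian. By their rotation invariance, we may then rotate $Ay$ to be parallel to $Gy$. Since $\mathbb E(|Ay|-|Gy|)^2=O(N)$, we get
$$|\mathbb E\sigma(A,T_{I,y})^2-\mathbb E\sigma(G,T_{I,y})^2|\le C\varepsilon+o(1)$$
uniformly over the pieces.

Apply (8) to every piece. Outside an exponentially unlikely event, both $\sigma(A,T)^2$ and $\sigma(G,T)^2$ lie within $C'\varepsilon$ of the number $\min_{I,y}\mathbb E\sigma(G,T_{I,y})^2$. The proposition follows. ∎

**Proof of Theorem 2.** Part (a) follows from Propositions 9 and 11 and the Borel–Cantelli lemma. For (b), it remains to show that $\limsup\mathbb E\sigma(G,T_N)^2\le\Delta^2$.

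Fix $\varepsilon>0$. By Lemma 6, for each large $M$ there is a finite $\Sigma\subset T_M$ with
$$W_\gamma(\Sigma)\ge W_\gamma(\mathbf T)-\varepsilon\quad\text{for all }\gamma\in\mathcal K_{\delta+1}.$$
Here the lemma is applied first to the sets $T_M$, and then to finite sets increasing to a dense subset of $T_M$.

Put $d=\lfloor\delta M\rfloor+1$ and $\delta'=d/M>\delta$. We have $S_\gamma(\delta')\le(\delta'/\delta)S_\gamma(\delta)$ and $S_\gamma(\delta)\le\|\gamma\|/2+\sqrt{\delta\tau}$. So for large $M$, we have $S_\gamma(\delta')\le S_\gamma(\delta)+\varepsilon$ on $\mathcal K_{\delta+1}$.

Write $N=kM+r$ with $N_0\le r<N_0+M$. Then $T_N$ contains $\Sigma^k\times\{x_r\}$ for a fixed $x_r\in T_r$, and $n\le kd$ for large $N$. The last $r$ coordinates change $\sigma$ by $O(N^{-1/2})$ in $L^2$, and adding rows increases $\sigma$. By Proposition 10 and (2),
$$\limsup\mathbb E\sigma(G,T_N)^2\le\sup_{\tau>0}\,[2\sqrt\tau\,\Delta-\tau]+4\varepsilon=\Delta^2+4\varepsilon.\qquad∎$$

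## 7. Proof of Theorem 1

### 7.1 Reduction to one dimension

Fix $0<\kappa<1$. Let $T_N^\star(\kappa)$ be the set of $x\in\mathbb S_N$ that admit labels $\xi_i\in\{0,1\}$ with $\sum\xi_i\le\kappa N$ and the conditions below. We include a third case, $\star=0$, which describes sparse vectors.

| $\star$ | allowed pairs $(x_i,\xi_i)$ | $\phi(x,\xi)$ | constraint |
|---|---|---|---|
| $\pm$ | all | $(2\xi-1)\lvert x\rvert$ | $\sum\phi(x_i,\xi_i)\ge0$ |
| $+$ | $x_i\le0$ if $\xi_i=0$ | $x$ | $\sum\phi(x_i,\xi_i)=0$ |
| $0$ | $x_i=0$ if $\xi_i=0$ | $0$ | none |

All three families are product-closed. In the first two cases, $k^\star(A)<\lfloor\kappa N\rfloor$ exactly when $\ker A$ meets $T_N^\star(\kappa)$.

Put $f^0_{a,\mu,\lambda}(z)=(z^2/(2a)-\lambda)_+$. In each case,
$$f^\star_{a,\mu,\lambda}(z)=\sup_{(x,\xi)\text{ allowed}}\big[xz-ax^2/2+\mu\phi(x,\xi)-\lambda\xi\big].$$

**Lemma 12.** *For $\gamma\in\Gamma$,*
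$$W_\gamma(\mathbf T^\star(\kappa))=\min_{a>0,\ \mu,\ \lambda\ge0}\big[a/2+\kappa\lambda+\mathcal C_\gamma f^\star_{a,\mu,\lambda}\big].$$

*Proof.* For $T=T_N^\star(\kappa)$ we have $h_T(z)\le N(a/2+\kappa\lambda)+\sum_if^\star_{a,\mu,\lambda}(z_i)$. This proves "$\le$".

For the converse, consider finite mixtures of allowed scalar pairs $(X,\xi)$ as in Lemma 5. Average $J_\gamma$ and all expectations over the mixture. Let $\mathcal V(s,\kappa',r)$ be the supremum of $J_\gamma$ subject to
$$\mathbb EX^2=s,\qquad\mathbb E\xi\le\kappa',\qquad\mathbb E\phi\ge r\ \ (\star=\pm),\qquad\mathbb E\phi=r\ \ (\star=+).$$
Omit $r$ when $\star=0$.

The function $\mathcal V$ is concave. It is finite near $(1,\kappa,0)$, because $J_\gamma\le\sqrt s+s\|\gamma\|/2$ and mixtures of constants are feasible. So it has a supergradient $(a/2,\lambda,-\mu)$ at that point. Monotonicity gives $\lambda\ge0$, and $\mu\ge0$ when $\star=\pm$. The supergradient inequality and Lemma 5 give
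$$a/2+\kappa\lambda+\mathcal C_\gamma f^\star_{a,\mu,\lambda}\le\mathcal V(1,\kappa,0).$$
Finiteness of the left side forces $a>0$.

It remains to show that $\mathcal V(1,\kappa,0)\le W_\gamma(\mathbf T^\star(\kappa))$. Take a feasible mixture. Assign its components to the $N$ coordinates in the given proportions, driven by independent Brownian motions. By the law of large numbers, the resulting vector $\mathbf X$ satisfies the defining constraints of $T_N^\star(\kappa)$ up to $o(N)$, in probability.

We repair $\mathbf X$ in three moves.

1. Make the number of labels equal to 1 exactly $\lfloor\kappa N\rfloor$. Raising a label is harmless. If there are too many, replace the $o(N)$ labeled entries of smallest modulus by $(0,0)$.
2. Move each labeled entry by $o(1)$ to restore the constraint on $\phi$.
3. Rescale to $\mathbb S_N$.

This shows that $\operatorname{dist}(\mathbf X,T_N^\star(\kappa))^2/N\to0$ in probability. By uniform integrability it also tends to 0 in mean. So replacing $\mathbf X$ by a nearest point of $T_N^\star(\kappa)$ changes $J_\gamma$ by $o(N)$. Since $J_\gamma$ is additive over coordinates, Lemma 5 completes the proof. ∎

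The case $\star=0$ determines the lower restricted isometry constant. For earlier bounds, see [BT].

**Corollary 13.** *Almost surely,*
$$\min_{0<\|x\|_0\le\kappa N}\frac{|Ax|}{\sqrt N\,|x|}\longrightarrow\sup_{\gamma\in\Gamma,\ a>0,\ \lambda\ge0}\big[S_\gamma(\delta)-a/2-\kappa\lambda-\mathcal C_\gamma f^0_{a,0,\lambda}\big]_+ .$$

### 7.2 From approximate to exact kernel vectors

Let $\delta<1$ and $\star\in\{+,\pm\}$. By Theorem 2 and Lemma 12, the limit of $\sigma(A,T_N^\star(\kappa))$ is positive exactly when $\kappa<\kappa^\star(\delta)$. For such $\kappa$, we have $k^\star(A)\ge\lfloor\kappa N\rfloor$ eventually. Since $k^\star\le N/2$ whenever $n+1<N$, it follows that $\kappa^\star\le1/2$. Section 8.1 shows directly that $\kappa^\star>0$.

Now let $\kappa^\star(\delta)<\kappa<1$. Almost surely there are $x\in T_N^\star(\kappa)$ with $|Ax|=o(N)$. We must produce an exact kernel vector.

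Fix $0<\varepsilon<\delta$ and put $s=n-\lfloor\varepsilon N\rfloor$. There are $c,C>0$ such that, almost surely, the following hold for large $N$.

1. $\|A\|\le C\sqrt N$, and $|A^{\mathsf T}y|\ge c\sqrt N|y|$ for all $y$.
2. $|Ay|\ge c\sqrt N|y|$ for all $s$-sparse $y$.
3. Some $v\in\ker A$ has $|v|\le2\sqrt N$ and $\sum v_i\ge cN$.

For $G$, item 1 is classical. Item 2 follows from a union bound over a $\theta$-net of the sparse unit vectors. The bound is $2^N(3/\theta)^s(C\theta)^n$, which is exponentially small for small $\theta$. Proposition 11, applied to $A^{\mathsf T}$ and to $A$, transfers both items to general entries.

For item 3, project $(1,\dots,1)$ onto $\ker G$ and rescale. This shows that, for small $c$, $\ker G$ meets $\{y\in\mathbb S_N:\sum y_i\ge2cN\}$ with probability tending to 1. By Proposition 11, some $y$ in this set has $|Ay|=o(N)$. By item 1, $y$ is within $o(\sqrt N)$ of $\ker A$.

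Let $I$ index the $s$ entries of $x$ of largest modulus. Then
$$c\sqrt N|x_I|\le|Ax_I|\le o(N)+C\sqrt N|x_{I^c}|.$$
Hence $|x_{I^c}|\ge c'\sqrt N$ for some $c'>0$, and so
$$|x_i|\ge c'\quad\text{for all }i\in I.\tag{9}$$
By item 1, there is $y$ with $|y|=o(\sqrt N)$ and $x+y\in\ker A$.

**Cross-polytope.** Enlarge the labeled set of $x$ by the $\lceil\varepsilon N\rceil$ largest remaining entries, obtaining a set $E$. By (9),
$$\|x_E\|_1-\|x_{E^c}\|_1\ge\varepsilon\|x\|_1\ge\varepsilon c's.$$
Since $\|y\|_1=o(N)$, the same difference is positive for $x+y$. Hence $k^\pm(A)\le(\kappa+\varepsilon)N+1$.

**Simplex.** Here $y$ could create many small positive entries, so we sparsify it. By item 3, we may also arrange that $\sum y_i=0$. Let $\widetilde A$ be $A$ with a row of ones appended. Let $P$ be the orthogonal projection onto $(\widetilde A\,\mathbb R^I)^\perp$. By item 2, its rank is at most $\varepsilon N+1$.

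With $\circ$ denoting the entrywise product, consider the polytope
$$\Big\{t\in[0,1/\varepsilon]^N:\ \sum t_i=N,\ \ P\widetilde A(t\circ y)=P\widetilde Ay\Big\}.$$
It contains $(1,\dots,1)$, so it has a vertex $t$. At most $\varepsilon N+2$ coordinates of $t$ lie strictly between the bounds, and at most $\varepsilon N$ equal $1/\varepsilon$. So $t$ has at most $2\varepsilon N+2$ nonzero coordinates.

By construction, $\widetilde A(y-t\circ y)=\widetilde Ay'$ for some $y'\in\mathbb R^I$. Items 1 and 2 give $|y'|=o(\sqrt N)$. Thus $x+t\circ y+y'$ is a nonzero vector in $\ker\widetilde A$.

By (9), each positive entry of this vector has $x_i>0$, or $t_i\ne0$, or $|y_i'|\ge c'$. The last possibility occurs $o(N)$ times. Hence $k^+(A)\le(\kappa+2\varepsilon)N+o(N)$.

Letting $\varepsilon\downarrow0$ and $\kappa\downarrow\kappa^\star(\delta)$ along sequences proves Theorem 1. ∎

## 8. Proof of Theorem 3

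We write $m$ for the constant profile of length 1 and value $m$.

### 8.1 The Donoho–Tanner curve

Let $\varphi$ and $\overline F$ be the standard normal density and upper tail. Let $H$ be the binary entropy in base $e$. Put $c=1$ for the simplex and $c=2$ for the cross-polytope. Define $\mu,s>0$ and $g$ by
$$g=1-c\overline F(\mu),\qquad\mu g=c\varphi(\mu)\frac{1-\delta}\delta,\qquad s\overline F(s)=(1-\rho)\varphi(s).$$
In the notation of [DT, §§2.4–2.5], $s=s_\rho$, and $\mu/\sqrt2$ is the minimizer in the external exponent. Their net exponent is
$$\Psi(\delta,\rho)=H(\delta)+\delta H(\rho)+\delta\log c+(1-\delta)\log g+\frac\delta2(s^2-\mu^2)+\delta(1-\rho)\log\overline F(s).$$
By [DT, §2.2], $0<\rho_S^\star<1/2$, and $\Psi(\delta,\rho)\le0$ for $0<\rho\le\rho_S^\star(\delta)$.

Suppose $s\ge\mu$. Put $\kappa=\delta\rho$ and $\theta=1-\mu^2/s^2$. Gaussian integration gives
$$U:=\mathbb Ee^{\theta(Z+\mu)^2/2}=\frac s\mu e^{(s^2-\mu^2)/2},$$
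$$V:=g+c\int_0^\infty\varphi(\mu+t)e^{\theta t^2/2}dt=g+cU\overline F(s)=g\,\frac{1-\kappa}{1-\delta}.$$
Here $V$ equals $\mathbb Ee^{\theta(Z+\mu)_-^2/2}$ or $\mathbb Ee^{\theta(|Z|-\mu)_+^2/2}$, according to the case. In particular $V\le U$. Substitution yields
$$\Psi(\delta,\rho)=H(\kappa)+\kappa\log(cU)+(1-\kappa)\log V+\frac\delta2\log(1-\theta).\tag{10}$$

If $s=\mu$, then $U=V=1$ and $\Psi>0$. Also $s\to\infty$ as $\rho\to0$. By continuity, $s>\mu$ at $\rho=\rho_S^\star(\delta)$. At this value of $\rho$, choose
$$a=\sqrt{\frac\delta{1-\theta}},\qquad m=\theta a,\qquad e^{-m\lambda}=\frac{\kappa V}{(1-\kappa)cU}<1.$$
The minimizer in $S_m(\delta)$ is $b=a$, so $m(S_m(\delta)-a/2)=-\frac\delta2\log(1-\theta)$.

The maximum of two positive numbers is strictly less than their sum. So $f=f^\star_{a,\mu,\lambda}$ satisfies
$$\mathbb Ee^{mf(Z)}<e^{-m\lambda}cU+V=\frac V{1-\kappa}.$$
With (10), this gives
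$$m\big[a/2+\kappa\lambda+\mathcal C_mf-S_m(\delta)\big]<\Psi(\delta,\rho)\le0.$$
Therefore $\kappa_1^\star>\delta\rho_S^\star$.

### 8.2 Constant profiles are not optimal

Write $\kappa_1=\kappa_1^\star(\delta)\in(0,1/2]$ and $W_m(\kappa)=W_m(\mathbf T^\star(\kappa))$.

*The best constant profile exists.* Fix a small $v>0$. Let $\ell(t)=\ell_0+mt$, with $\ell_0>0$ chosen so that $\int_0^1\ell^{-2}=v$. Let $x_0$ be a mixture of two constants that has mean 0 and variance $1-v$, and is positive with probability $\kappa_1/4$. Take
$$X=x_0+\int_0^1\frac{dB_t}{\ell(t)},\qquad\xi=\mathbf 1_{X>0}.$$
For small $v$, this mixture is feasible in the proof of Lemma 12 for every $\kappa\ge\kappa_1/2$. Since $m\int_t^1\ell^{-2}\le1/\ell(t)$ and $\ell_0\le1/(mv)$, we get
$$W_m(\kappa)-\frac m2\ge\frac12\int_0^1\frac{dt}\ell\ge\frac{\log(1+vm^2)}{2m}.$$
Taking $b=m+1/m$ gives
$$S_m(\delta)-\frac m2\le\frac{1+\delta\log(1+m^2)}{2m}.$$
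As $\delta<1$, the inequality $W_m(\kappa)<S_m(\delta)$ forces $m$ into a bounded interval, uniformly for $\kappa\ge\kappa_1/2$.

The function $W_m(\kappa)$ is uniformly Lipschitz in $m$ by Lemma 5, and concave in $\kappa$ by Lemma 12. Letting $\kappa\uparrow\kappa_1$ therefore gives $m\ge0$ with $W_m(\kappa_1)\le S_m(\delta)$. By Lemma 12, some $f=f^\star_{a,\mu,\lambda}$ satisfies
$$a/2+\kappa_1\lambda+\mathcal C_mf\le S_m(\delta).\tag{11}$$
Finiteness implies $a>m$.

Suppose that $\lambda=0$, or that $\star=\pm$ and $\mu=0$. Then $f(z)\ge(z+\mu)^2/(2a)$, so the left side of (11) is at least $S_m(1)>S_m(\delta)$. Both possibilities are therefore excluded. It follows that $\lambda>0$ and that the nondecreasing function $f'$ has a jump.

*A second step improves it.* Replace $m$ by $\gamma_h=m+h\mathbf 1_{[1-\varepsilon,1)}$, and replace $a$ by $a+h\varepsilon$. Let $\widetilde{\mathbb P}$ have density proportional to $e^{mf(B_1)}$, and put $Y_t=\widetilde{\mathbb E}[f'(B_1)\mid\mathcal F_t]$. Under $\widetilde{\mathbb P}$, the process $B$ has drift $mY_t$.

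The derivative of $m^{-1}\log\mathbb Ee^{mf}$ in $m$ is $m^{-2}$ times the relative entropy of the tilted law. Apply this on the last interval and use Girsanov's formula. The change of profile then contributes $\frac12\int_{1-\varepsilon}^1\widetilde{\mathbb E}Y_t^2\,dt$ to the derivative at $h=0$. (For $m=0$, the derivative is half a conditional variance, and the same expression results.) Also $\partial_af=-f'^2/2$ almost everywhere. So the left side of (11) has derivative
$$\frac\varepsilon2-\frac12\int_{1-\varepsilon}^1\widetilde{\mathbb E}(Y_1-Y_t)^2\,dt .$$

Since $f\ge0$, we have $\widetilde{\mathbb P}\ge c_1\mathbb P$ for some $c_1>0$. For $t\ge1/2$, restrict to the event that $B_t$ is within $\sqrt{1-t}$ of the jump of $f'$. This gives
$$\widetilde{\mathbb E}(Y_1-Y_t)^2\ge c_1\,\mathbb E\operatorname{Var}(f'(B_1)\mid B_t)\ge c_2\sqrt{1-t}.$$
So the derivative of the left side of (11) is at most $\varepsilon/2-c_3\varepsilon^{3/2}$.

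By the envelope theorem, the derivative of $S_{\gamma_h}(\delta)$ is
$$\frac12\int_{1-\varepsilon}^1\Big(\delta\int_0^t\ell_b^{-2}\Big)dt=\frac\varepsilon2-O(\varepsilon^2).$$
For small $\varepsilon$ and then small $h>0$, inequality (11) becomes strict. Hence $\kappa^\star(\delta)>\kappa_1$. ∎

## 9. Proof of Theorem 4

The lower bound on $k^\pm(G)$ is in [DT, §7.2]. Since $k^\pm\le k^+$, it suffices to bound $k^+(G)$ from above. Put
$$\Lambda=\log(N/n),\qquad\iota=\frac1{2e},\qquad k=\lceil(1+\varepsilon)\iota n/\Lambda\rceil,\qquad M=\lceil N/n\rceil.$$
Then $k\to\infty$, $k=o(n)$, $kM=o(N)$ and $M^k\ge e^{\iota n}$.

*A short barycenter.* Set aside $k$ groups of $M$ columns. For each choice $\omega$ of one column per group, let $X_\omega$ be the sum of the chosen columns divided by $\sqrt k$. Let $Y$ count the choices with $|X_\omega|^2\le n/e$. By Cramér's theorem,
$$\mathbb EY=M^ke^{-\iota n+o(n)}.$$

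Suppose two choices agree in $qk$ groups. By the exponential Markov inequality, for any $\lambda\ge0$, both are counted with probability at most $e^{-nr_\lambda(q)}$, where
$$r_\lambda(q)=\tfrac12\log\big((1+\lambda)^2-\lambda^2q^2\big)-\lambda/e .$$
This function is concave in $q$. For $\lambda_1=e-1$ and $\lambda_2=(e-1)/2$,
$$r_{\lambda_1}(0)=2\iota,\qquad r_{\lambda_1}(0.7)>0.258,\qquad r_{\lambda_2}(0.7)>0.248,\qquad r_{\lambda_2}(1)=\iota.$$
Since $1.3\iota<0.24$, concavity gives $\max(r_{\lambda_1},r_{\lambda_2})\ge(2-q)\iota$ on $[0,1]$. Therefore
$$\mathbb EY^2\le\sum_{j=0}^k\binom kjM^{2k-j}e^{-(2-j/k)\iota n}\le2^kM^{2k}e^{-2\iota n}.$$
It follows that $\mathbb P(Y>0)\ge e^{-o(n)}$.

The minimum of $|X_\omega|$ is a 1-Lipschitz function of $G$. By Gaussian concentration, it is at most $(1+o(1))\sqrt{n/e}$ with probability tending to 1. So some $k$ columns have a barycenter of norm at most
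$$(1+o(1))\sqrt{2\Lambda/(1+\varepsilon)}.$$

*A large ball.* Let $a_j$ range over the $N'=(1-o(1))N$ remaining columns. Their convex hull contains the centered ball of radius
$$\min_{|y|=1}\ \max_{|I|=n}\ \frac1n\sum_{j\in I}a_j\cdot y,$$
provided this number is positive. By Gordon's min–max inequality [G], its mean is at least
$$\mathbb E\max_{|I|=n}\frac1n\sum_{j\in I}Z_j-1\ge(1-o(1))\sqrt{2\Lambda}.$$
For the last inequality, take the maximum in each of $n$ groups of size $\lfloor N'/n\rfloor$. The radius is an $n^{-1/2}$-Lipschitz function of $G$, so it concentrates.

With probability tending to 1, the barycenter therefore lies in the convex hull of the other columns. This gives a kernel vector with sum zero and $k$ positive entries, so $k^+(G)<k$.

Finally, let $\delta_j\to0$. Choose $N_j$ so large that $\log N_j=o(\delta_jN_j)$, and that Theorem 1 at $n_j=\lfloor\delta_jN_j\rfloor$ has relative error at most $1/j$ with probability at least $1-1/j$. Comparing the two estimates gives the asymptotics of $\kappa^\star$. ∎
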